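\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{example}{Example}

\newcommand{\C}{{\mathbb C}}\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}\newcommand{\Q}{{\mathbb Q}}
\newcommand{\an}{{\mathcal O}}\newcommand{\mer}{{\mathcal M}}
\newcommand{\ceros}{{\mathcal Z}}\newcommand{\ideal}{{\mathcal I}}
\newcommand{\cF}{{\mathcal F}}\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}\newcommand{\cV}{{\mathcal V}}
\newcommand{\gtp}{{\mathfrak p}}\newcommand{\gtq}{{\mathfrak q}}
\newcommand{\gtm}{{\mathfrak m}}\newcommand{\gta}{{\mathfrak a}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\codim}{\operatorname{codim}}
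\newcommand{\rk}{\operatorname{rk}}\newcommand{\veps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Cohomology of fields of meromorphic functions]{On the cohomology of fields of meromorphic functions on Stein spaces and $C$-analytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a reduced Stein space of finite dimension. We prove that \emph{the \'etale cohomology modulo $2$ of the ring $\mer(S)$ of meromorphic functions is the direct limit of the singular cohomology of the complements of the nowhere dense analytic subsets of $S$}. This answers, at the prime $2$, a question of Benoist, who settled the case $\dim(S)\leq2$. The main step is a theorem of Tsen--Lang type: if $S$ is irreducible of dimension $n$, any $r$ quadratic forms over $\mer(S)$ in more than $C(n)r$ variables have a common non-trivial zero.

For an irreducible $C$-analytic set $X$ we deduce a topological description of the graded Witt ring of $\mer(X)$ and, for each $r$, of its sums of $2^r$ squares. In particular, the real Nullstellensatz holds for the saturated real radical with no hypothesis on the zero-set.
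\end{abstract}

\maketitle

\section*{Introduction}

In this paper we compute the Galois cohomology modulo $2$ of the field of meromorphic functions on a Stein space or on a $C$-analytic set. By the Milnor conjectures, this cohomology governs the quadratic forms over the field.

The motivation comes from the work of Acquistapace, Broglia and Fernando \cite{abf}. They prove a Nullstellensatz for $C$-analytic sets in terms of \L ojasiewicz's radical, and they show that the real radical can take its place when Hilbert's 17th Problem has a positive answer along the zero-set. That problem asks whether one particular cohomology class vanishes. Behind it lies a broader question: \emph{is the arithmetic of global meromorphic functions determined by topology?} Benoist has shown that \'etale and singular cohomology with finite coefficients agree for:
\begin{itemize}
\item[(1)] germs along a Stein compact set \cite{b1};
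\item[(2)] meromorphic functions on Stein spaces of dimension $\leq2$ \cite{b2};
\item[(3)] holomorphic functions on Stein spaces of finite dimension \cite{b3}.
\end{itemize}
Whether the bound on the dimension in (2) can be removed is left open in the introductions of \cite{b2} and \cite{b3}. We remove it for coefficients $\Z/2$.

\subsection*{The complex case}
All Stein spaces are reduced and finite dimensional. Cohomology has coefficients $\Z/2$ unless others are displayed; it is \'etale for schemes and rings. One cannot simply compare an affine open subset of $\Spec\an(S)$ with the corresponding open subset of $S$, as observed in \cite{b2}. The obstruction is the unboundedness of multiplicities, which also affects the Nullstellensatz.

\begin{example}
Let $P,F\in\an(\C)$ vanish exactly at the integers $k\geq1$, with multiplicities $1$ and $k$ respectively, and let $S:=\{y(y-F(x))=0\}\subset\C^2$. The set $S\setminus\ceros(P)$ has two connected components. The idempotent $y/F$ that separates them does not belong to $\an(S)[1/P]$, although it belongs to $\an(S)[1/F]$.
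\end{example}

Our main result says that nothing else goes wrong.

\begin{mthm}[Comparison]\label{main}
Let $Z$ be a closed analytic subset of a Stein space $S$. If $I$ runs over the finitely generated ideals of $\an(S)$ with zero-set $Z$, then
$$
\varinjlim_I H^k(\Spec\an(S)\setminus V(I))\longrightarrow H^k(S\setminus Z)
$$
is an isomorphism for all $k\geq0$. In particular,
$$
H^k(\mer(S))=\varinjlim_Z H^k(S\setminus Z),
$$
where $Z$ runs over the nowhere dense closed analytic subsets of $S$.
\end{mthm}

The same follows for coefficients $\Z/2^m$ by the five lemma. If $S$ is irreducible, Theorem \ref{main} and \cite{v} imply that every singular class of positive degree on $S\setminus Z$ becomes, after enlarging $Z$, a \emph{finite} sum of products of classes of double coverings $y^2=f$ with $f\in\mer(S)$. This is so however complicated the singularities of $S$ and $Z$ become at infinity.

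To treat infinitely many singularities at once we need a uniform bound for the degree of a field extension that kills a cohomology class. It is supplied by the following result.

\begin{mthm}[Tsen--Lang theorem for quadrics]\label{tsen}
Let $S$ be an irreducible Stein space of dimension $n$ and put $C(n):=2^{4n^2+13n+9}$. Any $r$ quadratic forms over $\mer(S)$ in more than $C(n)r$ variables have a common non-trivial zero.
\end{mthm}

We have not tried to optimise $C(n)$. As the bound is linear in $r$, it passes unchanged to all algebraic extensions of $\mer(S)$, and this is what we use.

\subsection*{The real case}
Let $X\subset\R^d$ be an irreducible $C$-analytic set and $\mer(X)$ the field of fractions of $\an(X)$. The group $G:=\Z/2$ acts by conjugation on the invariant Stein complexifications $S$ of $X$. We write $H^*_G$ for equivariant cohomology. A nowhere zero invariant function $f$ has a class $(f)\in H^1_G$, given by the covering $y^2=f$, and we put $\omega:=(-1)$.

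\begin{mthm}\label{real}
Let $X$ be an irreducible $C$-analytic set of dimension $n$ and ${\mathsf I}$ the fundamental ideal of the Witt ring of $\mer(X)$. Let $S$ run over the invariant Stein complexifications of $X$ and $Z$ over their invariant nowhere dense closed analytic subsets. Then:
\begin{itemize}
\item[(i)] ${\mathsf I}^k/{\mathsf I}^{k+1}=H^k(\mer(X))=\varinjlim H^k_G(S\setminus Z)$ for all $k\geq0$.
\item[(ii)] A non-zero $f\in\mer(X)$ is a sum of $2^r$ squares in $\mer(X)$ if and only if $(f)\,\omega^r=0$ in $H^{r+1}_G(S\setminus Z)$ for some $S$ and $Z$.
\item[(iii)] If $f\in\an(X)$ is positive semidefinite, the previous condition holds for $r=n$.
\end{itemize}
\end{mthm}

Assertion (iii) is Hilbert's 17th Problem with Pfister's bound. For compact $X$ see \cite{j,rz} and, concerning the bound, \cite{b1}; for normal surfaces see \cite{adr,b2}. Applied to $\R^d$, it says that all $C$-analytic sets are $H$-sets in the sense of \cite{abf}. Hence \cite[Thm.~3]{abf} gives
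$$
\ideal(\ceros(\gta))=\widetilde{\sqrt[\mathsf r]{\gta}}
$$
for every ideal $\gta$ of the ring of analytic functions on any $C$-analytic set, where the tilde denotes saturation.

Two questions are not settled here. We do not prove Theorem \ref{main} for odd primes (see Remark \ref{odd}), and we do not decide whether the real radical and \L ojasiewicz's radical agree on $\R^d$ before saturating.

\subsection*{Structure of the article}
Section \ref{s1} collects the results that we quote. In Section \ref{s2} we study a non-degeneracy condition for systems of quadratic forms. In Section \ref{s3} we show that it can be extended, with a controlled loss, across the closed point of a local ring. In Section \ref{s4} we glue local zeros and prove Theorem \ref{tsen}. Section \ref{s5} turns this theorem into a computation of the cohomology of infinite products of rings. Theorems \ref{main} and \ref{real} are proved in Sections \ref{s6} and \ref{s7}.

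\section{Preliminaries on Stein algebras and \'etale cohomology}\label{s1}

\subsection{Local rings of a Stein algebra}\label{loc}
Let $A:=\an(S)$, let $W\subset S$ be an irreducible analytic set and let $\gtp$ be its ideal. For a coherent sheaf $\cF$ write $\cF_\gtp:=H^0(S,\cF)_\gtp$. The following facts are standard consequences of Cartan's Theorems A and B and of Forster's Nullstellensatz (compare \cite[1.1, 2.1, 2.3]{abf}).

The ring $A_\gtp$ is noetherian, and it is regular if $S=\C^d$. Its primes correspond to the irreducible analytic sets $W'\supset W$ and have residue fields $\mer(W')$. The module $\cF_\gtp$ is finitely generated, and it vanishes exactly when the support of $\cF$ does not contain $W$. The functor $\cF\mapsto\cF_\gtp$ is exact and respects tensor products. A coherent sheaf of ideals has finitely many global sections that define its zero-set.

Moreover, \emph{each point of $S$ has a neighbourhood whose points all lie in the spectrum of a single excellent localisation of $A$}. For $S=\C^d$, invert the functions without zeros on a closed polydisc. The resulting ring is noetherian by Frisch's theorem and faithful flatness, and it is excellent by the Jacobian criterion \cite[Thm.~102]{ma}. In general use a proper injective holomorphic map $S\to\C^{2\dim(S)+1}$, which exists by \cite{n}. It follows that $A_{\gtm_x}\to\an_{S,x}$ is a regular homomorphism for each $x\in S$, since both rings have the same completion.

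\subsection{Quoted results}
We use the following theorems.
\begin{itemize}
\item[(E1)] $H^k(\an(S))=H^k(S)$ for every Stein space $S$ \cite[Thm.~1.2]{b3}.
\item[(E2)] If $I\subset\an(S)$ is finitely generated and $x\in S$, then $H^k(\Spec\an_{S,x}\setminus V(I))$ is the limit of $H^k(U\setminus\ceros(I))$ over the neighbourhoods $U$ of $x$ \cite[Thm.~6.1]{b1}.
\item[(E3)] (Formal glueing.) Let $R\to R'$ be a homomorphism of arbitrary commutative rings and $I\subset R$ a finitely generated ideal such that $R/I^m=R'/I^mR'$ for all $m$. Then $H^k_{V(I)}(R)=H^k_{V(I)}(R')$ (Fujiwara--Gabber; see \cite[\S6]{bm} for this generality).
\item[(E4)] $H^k(R)=H^k(R/J)$ for every henselian pair $(R,J)$ \cite{g}.
\item[(E5)] For an open immersion of excellent $\Q$-schemes, the higher direct images of $\Z/2$ are constructible and commute with regular base change \cite[XIX]{sga}.
\item[(E6)] For a field $F$ of characteristic $0$ there are natural isomorphisms ${\mathsf I}^k/{\mathsf I}^{k+1}\to H^k(F)$ that send Pfister forms to symbols \cite{v,ovv}. By the Arason--Pfister theorem \cite[Ch.~X]{l}, a Pfister form is therefore hyperbolic if and only if its symbol vanishes.
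\end{itemize}

\section{Good systems of quadratic forms}\label{s2}

A \emph{system} over a $\Q$-algebra is a symmetric bilinear map $\Phi:V\times V\to T$ of finitely generated modules. For a submodule $U\subset V$ we denote by $\Phi[U]$ the submodule generated by $\Phi(U\times U)$. The \emph{fibre} at a prime is obtained by tensoring with its residue field. We use the same words for coherent sheaves.

\begin{defn}
A system over a field is \emph{$\kappa$-good} if
$$
\kappa\codim_T\Phi[U]\leq\codim_VU
$$
for every subspace $U\subset V$. It is \emph{geometrically $\kappa$-good} if it is $\kappa$-good over the algebraic closure.
\end{defn}

A good system satisfies $\Phi[V]=T$. The condition does not change if $V$ is replaced by a space that surjects onto it. As Grassmannians are proper, geometric $\kappa$-goodness is a Zariski open condition, defined over $\Q$, on the coefficients of $\Phi$ and of a matrix presenting $T$.

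For a system of coherent sheaves it follows that the points with $\kappa$-good fibre form an open set. Also, in the notation of \S\ref{loc}, \emph{the fibre at $\gtp$ is geometrically $\kappa$-good if and only if the fibres at the points of $W$ are $\kappa$-good outside a nowhere dense analytic subset}. To see this, choose global sections that form bases of the fibres at $\gtp$.

\begin{lem}\label{descent}
A $\kappa$-good system over a field $k$ is geometrically $\kappa/2$-good.
\end{lem}
\begin{proof}
Let $k'=k[x]/(g)$ be a finite extension, $U\subset V\otimes k'$ a subspace and $U'\subset V[x]$ its preimage. For a submodule $P$ of $V[x]$ or of $T[x]$, let $P_a$ be the space of coefficients of $x^a$ of its elements of degree $\leq a$. The codimension of $P$ over $k$ is $\sum_a\codim P_a$. Both $\Phi[U']_{2a}$ and $\Phi[U']_{2a+1}$ contain $\Phi[U'_a]$, so
$$
\kappa\dim_k\big((T\otimes k')/\Phi[U]\big)\leq\kappa\dim_k\big(T[x]/\Phi[U']\big)\leq2\dim_k\big((V\otimes k')/U\big).
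$$
Now divide by $[k':k]$.
\end{proof}

The next lemma allows us to join two general zeros of a good system through a third one. Its first step is the tangent space argument of \cite{akz,cm}, and its second step is the finite field version of Birch's method \cite{bi}.

\begin{lem}\label{pairs}
Let $\Phi$ be a $\kappa$-good system over $\C$ with $\kappa\geq16$ and let $\Gamma:=\{v\in V:\ \Phi(v,v)=0\}$. Outside a subset of $\Gamma^2$ of dimension $\leq2(\dim V-\dim T)-\kappa/4$, the pairs $(s,e)\in\Gamma^2$ satisfy:
\begin{itemize}
\item[$(*)$] the map $V\to T^2$, $v\mapsto(\Phi(s,v),\Phi(e,v))$ is onto, and its kernel $H$ carries a $\kappa/4$-good system $\Phi:H\times H\to T$.
\end{itemize}
In particular, such pairs exist.
\end{lem}
\begin{proof}
For $\lambda\in T^*$ denote by $\rk\lambda$ and $\ker\lambda$ the rank and the kernel of the form $\lambda\Phi$. Write $\nu:=2(\dim V-\dim T)$.

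\smallskip\noindent{\sc Step 1}. \emph{The forms $\lambda$ of rank $\rho$ constitute a variety of dimension $\leq\rho/\kappa$.} Indeed, a tangent vector to this variety at $\lambda$ is a form that vanishes on $\ker\lambda\times\ker\lambda$. It thus annihilates $\Phi[\ker\lambda]$, whose codimension is $\leq\rho/\kappa$. Considering the multiples of $\lambda$, we see that $\rk\lambda\geq\kappa$ if $\lambda\neq0$.

\smallskip\noindent{\sc Step 2}. \emph{If $D\subset V^2$ is a subspace of codimension $\sigma$, then}
\begin{equation}\label{count}
\dim(\Gamma^2\cap D)\leq\nu-\sigma+2\sigma/\kappa.
\end{equation}
For $\mu=(\mu_1,\mu_2)\in(T^*)^2$ consider the form $\mu_1\Phi\perp\mu_2\Phi$ on $V^2$. Its rank drops at most by $2\sigma$ on $D$. By Step 1, the variety $Y_\rho$ of those $\mu$ that have rank $\rho$ on $D$ has dimension $\leq(\rho+2\sigma)/\kappa$. Specialise all data to a finite field of odd characteristic, preserving the dimensions involved. Over an extension with $q$ elements, the Gauss sum of a form of rank $\rho$ on $D$ has modulus $q^{\dim D-\rho/2}$. Orthogonality of characters gives
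$$
\#(\Gamma^2\cap D)({\mathbb F}_q)\leq q^{\nu-\sigma}\sum_\rho\#Y_\rho({\mathbb F}_q)\,q^{-\rho/2}=O(q^{\nu-\sigma+2\sigma/\kappa}),
$$
and \eqref{count} follows from the Lang--Weil estimate.

\smallskip\noindent{\sc Step 3}. Put $|\mu|:=\max\{\rk\mu_1,\rk\mu_2\}$ and
$$
D_{\lambda,\mu}:=\{(s,e)\in V^2:\ \mu_1\Phi(s,v)+\mu_2\Phi(e,v)=0\ \ \forall v\in\ker\lambda\}.
$$
Let $\Sigma$ be the union of the sets $\Gamma^2\cap D_{\lambda,\mu}$ with $\mu\neq0$ and $|\mu|\geq2\rk\lambda$. For such a pair with $|\mu|=\rho$, the codimension of $D_{\lambda,\mu}$ is at least $\rho-\rk\lambda\geq\rho/2$. These pairs form a family of dimension $\leq3\rho/\kappa$. By \eqref{count} they contribute to $\Sigma$ a set of dimension at most
$$
\nu-\frac{\rho}{2}+\frac{4\rho}{\kappa}\leq\nu-\frac{\rho}{4}\leq\nu-\frac{\kappa}{4}.
$$

Let $(s,e)\in\Gamma^2\setminus\Sigma$. The case $\lambda=0$ shows that $V\to T^2$ is onto. Now let $\lambda$ have rank $\rho$. The annihilator of $H+\ker\lambda$ in $V^*$ is identified with the vector space of all $\mu$ such that $(s,e)\in D_{\lambda,\mu}$. Its non-zero elements satisfy $|\mu|<2\rho$, so its dimension is $\leq4\rho/\kappa\leq\rho/4$. Hence $\lambda$ has rank $\geq\rho/2$ on $H$.

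Finally, let $U\subset H$ have codimension $\sigma$. A form that annihilates $\Phi[U]$ has rank $\leq2\sigma$ on $H$, so it has rank $\leq4\sigma$ on $V$. By Step 1 we get $\codim\Phi[U]\leq4\sigma/\kappa$, which proves $(*)$. The last assertion holds because $\dim\Gamma^2\geq\nu$.
\end{proof}

\section{Good reduction over local rings}\label{s3}

We shall improve a bad fibre by passing to a submodule that maximises a numerical function, in the spirit of semistable reduction \cite{la,ko}. The purpose of this section is to show that the function is bounded.

Let $(R,\gtm)$ be a noetherian local ring and $\Phi$ a system such that $T/\Phi[V]$ has finite length. For a submodule $U\subset V$ of finite colength put $M:=V/U$ and $N:=T/\Phi[U]$, which also has finite length. Fix $x\in\gtm$ and consider the non-increasing sequences of lengths
$$
\rho_a:=\ell(x^aM/x^{a+1}M),\qquad\delta_a:=\ell(x^aN/x^{a+1}N).
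$$
The submodule $U_a:=(U:x^a)+xV$ has colength $\rho_a$. As $x^{2a}\Phi[(U:x^a)]\subset\Phi[U]$, we have
\begin{equation}\label{layers}
\delta_{2a}\leq\ell\big(T/(\Phi[U_a]+xT)\big),\qquad\ell(N)\leq2\sum_a\delta_{2a},\qquad\ell(M)=\sum_a\rho_a.
\end{equation}

\begin{lem}\label{thick}
If $\gtm$ has $c$ generators and the fibre at $\gtm$ is $\kappa$-good, then $\kappa\,\ell(N)\leq2^c\ell(M)$.
\end{lem}
\begin{proof}
For $c=0$ this is the definition. Otherwise let $x$ be one of the generators, apply the induction hypothesis to $U_a/xV$ over $R/(x)$ and use \eqref{layers}.
\end{proof}

\begin{prop}\label{bounded}
Let $R:=k[[z_1,\ldots,z_c]]$ and assume that the fibres of $\Phi$ at all non-maximal primes are geometrically $\kappa$-good. Then there exists a constant $\gamma$ such that
$$
\kappa\,\ell(T/\Phi[U])\leq4^c\ell(V/U)+\gamma
$$
for every submodule $U\subset V$ of finite colength.
\end{prop}
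\begin{proof}
Note that $T/\Phi[V]$ has finite length. We argue by induction on $c$, the case $c=0$ being trivial. Put $x:=z_c$.

\smallskip\noindent{\sc Step 1}. \emph{Fix $\rho\geq0$. The following holds for all large $\theta$. If $U\supset x^\theta V$ is a submodule such that $V/U$ is free of rank $\rho$ over $k[x]/(x^\theta)$, then $N':=T/(\Phi[U]+x^\theta T)$ satisfies $\kappa\,\ell(x^{\theta-1}N')\leq2^{c-1}\rho$.}

Suppose that there are counterexamples $U^\theta$, with quotients $N^\theta$, for infinitely many $\theta$. Choose a non-principal ultrafilter on these indices, let $k^*$ be the corresponding ultrapower of $k$, and extend the system to $R^*:=k^*[[z_1,\ldots,z_c]]$.

For fixed $j$ and $\theta\geq j$, the module $V/(U^\theta+x^jV)$ has length $j\rho$. Hence both this module and $N^\theta/x^jN^\theta$ are killed by a power of $\gtm$ that does not depend on $\theta$. The ultraproducts of the former modules are therefore compatible quotients of $V^*:=V\otimes R^*$. Their inverse limit is a quotient $M^*=V^*/U^*$, free of rank $\rho$ over $k^*[[x]]$. If $N^*:=(T\otimes R^*)/\Phi[U^*]$, then $N^*/x^jN^*$ is the ultraproduct of the modules $N^\theta/x^jN^\theta$. Thus $N^*$ is finite over $k^*[[x]]$, and
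$$
\kappa\dim_{k^*}(x^{j-1}N^*/x^jN^*)>2^{c-1}\rho\quad\text{for all }j\geq1.
$$
Consequently, the rank of $N^*$ over $k^*[[x]]$ exceeds $2^{c-1}\rho/\kappa$.

On the other hand, $M^*[1/x]$ and $N^*[1/x]$ have finite length over $R^*[1/x]$. At a maximal ideal $\gtq$ of this ring, the local ring is regular of dimension $c-1$. The fibre at $\gtq$ is $\kappa$-good because $\gtq\cap R\neq\gtm$. Lemma \ref{thick} gives $\kappa\,\ell(N^*_\gtq)\leq2^{c-1}\ell(M^*_\gtq)$. Multiplying by the residual degrees over $k^*((x))$ and adding, we find that the rank of $N^*$ is $\leq2^{c-1}\rho/\kappa$, a contradiction.

\smallskip\noindent{\sc Step 2}. The induction hypothesis over $R/(x)$ and \eqref{layers} provide a constant $\gamma_1\geq1$, independent of $U$, such that
\begin{equation}\label{crude}
\kappa\delta_{2a}\leq4^{c-1}\rho_a+\gamma_1.
\end{equation}
Choose $\theta$ as in Step 1 for all $\rho<\gamma_1$. We claim that
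\begin{equation}\label{fine}
\kappa\delta_{2a}\leq2\cdot4^{c-1}\rho_a
\end{equation}
for all but at most $\theta(\gamma_1+1)$ indices $a$.

If $\rho_a\geq\gamma_1$, this follows from \eqref{crude}. For each value $\rho<\gamma_1$ discard the first $\theta$ indices at which the sequence takes that value. If $a$ is a remaining index with $\rho_a=\rho$ and $b:=a-\theta+1$, then $\rho_b=\cdots=\rho_a$. Hence
$$
V/\big((U:x^b)+x^\theta V\big)\cong x^bM/x^{b+\theta}M
$$
is free of rank $\rho$ over $k[x]/(x^\theta)$. The module $N'$ that Step 1 attaches to it surjects onto $x^{2b}N/x^{2b+\theta}N$. Thus $\kappa\delta_{2a}\leq\kappa\delta_{2b+\theta-1}\leq2^{c-1}\rho$, and \eqref{fine} holds.

By \eqref{crude} the total contribution of the discarded indices is bounded independently of $U$. We conclude by \eqref{layers}.
\end{proof}

\begin{prop}\label{improve}
Let $\Phi:\cV\times\cV\to\cT$ be a system of coherent sheaves on $\C^d$ and $\kappa$ a positive integer. Assume that the fibres are $\kappa$-good outside an analytic set $Y$ of dimension $\leq w$. Then there exists a coherent subsheaf $\cU\subset\cV$, equal to $\cV$ outside $Y$, such that the fibres of $\cU\times\cU\to\Phi[\cU]$ are $\kappa/2^{2d+1}$-good outside an analytic set of dimension $<w$.
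\end{prop}
\begin{proof}
Let $W$ be a $w$-dimensional component of $Y$ and $\gtp$ its ideal. An irreducible analytic set that strictly contains $W$ is not contained in $Y$. So the system $\cV_\gtp\times\cV_\gtp\to\cT_\gtp$ is geometrically $\kappa$-good at all non-maximal primes, and the same is true after completion. By Proposition \ref{bounded}, the integer
$$
\kappa\,\ell(\cT_\gtp/\Phi[U])-4^d\ell(\cV_\gtp/U)
$$
attains a maximum at some $U\subset\cV_\gtp$ of finite colength. If $\gtp U\subset U'\subset U$, maximality gives $\kappa\,\ell(\Phi[U]/\Phi[U'])\leq4^d\ell(U/U')$. Hence the closed fibre of $U\times U\to\Phi[U]$ is $\kappa/4^d$-good. By Lemma \ref{descent} it is geometrically $\kappa/2^{2d+1}$-good.

A high power of the ideal sheaf of $W$ times $\cV$, together with finitely many global sections, generates a subsheaf $\cU_W$ that equals $\cV$ outside $W$ and satisfies $(\cU_W)_\gtp=U$. The components $W$ form a locally finite family, so $\cU:=\bigcap_W\cU_W$ is coherent and $\cU_\gtp=U$ for each of them. The new system has the required fibres at the general points of each $W$, and it coincides with the old one outside $Y$.
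\end{proof}

\section{The Tsen--Lang theorem for Stein spaces}\label{s4}

A \emph{cube} in $\C^d=\R^{2d}$ is a product of $2d$ compact intervals, some of which may be points. A \emph{smooth zero} of a system of coherent sheaves is a section $s$ of $\cV$ such that $\Phi(s,s)=0$ and $\Phi(s,\cdot):\cV\to\cT$ is onto.

Near a cube we may choose a surjection $\an^a\to\cV$, a presentation $\an^b\xrightarrow{B}\an^r\to\cT\to0$ and a symmetric lift of $\Phi$. Then
$$
E:=\{(x,v,h):\ \Phi_x(v,v)=B_xh,\quad\Phi_x(v,\C^a)+B_x\C^b=\C^r\}
$$
is a manifold and its projection to the $x$-space is a submersion. The smooth zeros near a smaller cube are the images of the sections of $E$. Approximation of smooth zeros will mean uniform approximation of such lifts. A nowhere zero function $\mu$ acts on $E$ by $(v,h)\mapsto(\mu v,\mu^2h)$.

\subsection{Sprays}\label{sprays}
A \emph{spray} is a holomorphic family $f(x,p)$ of sections of a submersion, with $p$ in a ball centred at $0\in\C^m$. It is \emph{dominating} if $p\mapsto f(x,p)$ is a submersion to the fibre at $p=0$.

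Our manifolds are given by equations with surjective differential. Along a section over a convex set, this differential has a holomorphic right inverse and a trivial kernel bundle. By the implicit function theorem, a section near a cube is therefore the centre of a dominating spray. For the same reason, a spray can be lifted through a further submersion of this kind once its centre has been lifted, and parameters can be added to dominate the new fibres.

We need the Gromov--Forstneri\v c gluing lemma \cite[\S\S5.8--5.9]{f} in the following form. \emph{Let $t$ be a real coordinate, $Q$ a cube, $Q':=Q\cap\{t\leq c_2\}$ and $Q'':=Q\cap\{t\geq c_1\}$, where $c_1<c_2$. Let $f_\tau,g_\tau$ be sprays on fixed neighbourhoods of $Q',Q''$ with a fixed parameter ball. Suppose that, as $\tau\to\infty$, both converge near $Q'\cap Q''$ to the same dominating spray. Then, after shrinking the ball and the neighbourhoods, there exist for large $\tau$ holomorphic maps $\alpha_\tau,\beta_\tau$ near $Q',Q''$ that converge uniformly to $p$ and satisfy}
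$$
f_\tau(x,\alpha_\tau(x,p))=g_\tau(x,\beta_\tau(x,p))\quad\text{\emph{near} }Q'\cap Q''.
$$
For Oka properties of rationally connected fibrations see \cite{dgx}. Here we only need chains of two lines, and we argue directly.

\begin{prop}\label{cubes}
Let $Q\subset\C^d$ be a cube of real dimension $j$. Let $\Phi$ be a system of coherent sheaves near $Q$ whose fibres on $Q$ are $\kappa$-good, with $\kappa\geq4^j2^{d+3}$. Then:
\begin{itemize}
\item[(i)] There exists a smooth zero near $Q$.
\item[(ii)] Suppose that a hyperplane $\{t=c\}$ cuts $Q$ into two $j$-dimensional cubes $Q^-,Q^+$ that carry smooth zeros $s,e$ respectively. Then $s$ can be approximated on $Q^-$ by smooth zeros defined near $Q$.
\end{itemize}
\end{prop}
\begin{proof}
For $j=0$ the fibre of $E$ is non-empty by Lemma \ref{pairs}, so $E$ has a local section. Let $j\geq1$ and assume the result for $j-1$. Every slice $Q\cap\{t=c\}$ has a smooth zero on a neighbourhood. Hence $Q$ can be cut into finitely many slabs that carry smooth zeros, and (i) follows from (ii).

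To prove (ii) we may assume $Q^-=Q\cap\{t\leq0\}$, where $t$ is the real part of a complex affine function $\zeta$. Put $Q_0:=Q\cap\{t=0\}$.

\smallskip\noindent{\sc Step 1}. \emph{We may assume that $(s(x),e(x))$ satisfies $(*)$ for all $x$ near $Q_0$.} Embed $s$ and $e$ in dominating sprays $s(x,p')$ and $e(x,p'')$. The set of triples $(x,p',p'')$ at which $(*)$ fails is a finite union of locally closed analytic sets, because $(*)$ is a constructible condition on $(\Phi_x,B_x,s,e)$. By Lemma \ref{pairs} its fibres over the points $x$ have codimension $\geq\kappa/4>d$. Its projection to the parameter space has therefore measure zero, and we pick small parameters outside it.

\smallskip\noindent{\sc Step 2}. \emph{We construct a third zero, orthogonal to $s$ and $e$.} Near $Q_0$, the fibres of the kernel of $(\Phi(s,\cdot),\Phi(e,\cdot)):\cV\to\cT^2$ surject onto the spaces $H$ of $(*)$. By induction, the restriction of $\Phi$ to this kernel has a smooth zero $u$ near $Q_0$. Thus
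\begin{equation}\label{triple}
\begin{gathered}
\Phi(s,s)=\Phi(s,u)=\Phi(u,u)=\Phi(u,e)=\Phi(e,e)=0,\\
(\Phi(s,\cdot),\Phi(u,\cdot),\Phi(e,\cdot)):\cV\to\cT^3\ \text{ is onto.}
\end{gathered}
\end{equation}
Introducing an auxiliary variable $h$ for each equation, as in the definition of $E$, we see that \eqref{triple} defines a manifold. By the second line, its projections to $(s,e)$ and to $u$ are submersions to $E\times_{\C^d}E$ and to $E$.

According to \S\ref{sprays}, we can extend $s,u,e$ to sprays with a common parameter that satisfy \eqref{triple} near $Q_0$. Each of the three is a dominating spray of sections of $E$, and they are defined near $Q^-$, $Q_0$ and $Q^+$ respectively.

\smallskip\noindent{\sc Step 3}. \emph{We pass from $s$ to $u$ and from $u$ to $e$.} Take $\veps>0$ so small that $Q$ meets $\{t>7\veps\}$ and the three sprays are defined near $Q\cap\{0\leq t\leq7\veps\}$. Put $\mu_1:=\exp(\tau(\zeta-2\veps))$ and $\mu_2:=\exp(\tau(\zeta-5\veps))$. By \eqref{triple}, the following are sprays of sections of $E$:
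$$
\begin{array}{llll}
s&\text{for }t\leq\veps,\qquad&s+\mu_1u&\text{for }0\leq t\leq4\veps,\\[2pt]
\mu_1(u+\mu_2e)&\text{for }3\veps\leq t\leq7\veps,\qquad&\mu_1\mu_2e&\text{for }t\geq6\veps.
\end{array}
$$
Let $\tau\to+\infty$. On the first overlap, the first two sprays converge to $s$. On the second overlap, the middle two converge to $u$ after division by $\mu_1$. On the third overlap, the last two converge to $e$ after division by $\mu_1\mu_2$.

We apply the gluing lemma three times, from left to right. The changes of parameter tend to the identity, so they do not affect the remaining limits. The centre of the resulting spray is a smooth zero near $Q$, and it converges to $s$ on $Q^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tsen}]
Let $d:=2n+1$. A proper injective holomorphic map $S\to\C^d$ identifies $\mer(S)$ with the field of meromorphic functions of its image, so we may assume $S\subset\C^d$. View the forms as a system $\Phi$ on $\mer(S)^m$ with values in $\mer(S)^r$, where $m>C(n)r$.

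As in Schmidt's regularisation \cite{sc}, choose a subspace $U$ that maximises $\dim U-C(n)\dim\Phi[U]$. The maximum is positive, so $U\neq0$, and by maximality $U\times U\to\Phi[U]$ is $C(n)$-good. We may assume $\Phi[U]\neq0$, since otherwise we are done. After choosing bases and clearing denominators we obtain a system of free $\an_S$-modules. We regard them as coherent sheaves on $\C^d$. By Lemma \ref{descent} the fibres are $C(n)/2$-good outside an analytic set of dimension $<n$.

Apply Proposition \ref{improve} for $w=n-1,\ldots,0$. We get a subsystem that agrees with the previous one at a general point $x_0\in S$ and all of whose fibres are $\kappa$-good, with
$$
\kappa=\frac{C(n)}{2^{1+n(2d+1)}}=4^{2d}\,2^{d+3}.
$$
By Proposition \ref{cubes}(i) it has a smooth zero near every cube. Such a zero does not vanish at $x_0$, because the target has non-zero fibre there. Enlarging a cube one face at a time and using Proposition \ref{cubes}(ii), we can approximate a smooth zero near a $2d$-dimensional cube by smooth zeros near any larger cube.

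Exhaust $\C^d$ by cubes that contain $x_0$. We obtain zeros that converge uniformly on the compact subsets of $S$ to a vector of holomorphic functions that is non-zero at $x_0$. This vector is the required zero.
\end{proof}

\section{\'Etale cohomology of infinite products}\label{s5}

Fix $n$. We call a field \emph{admissible} if it is algebraic over $\mer(W)$ for some irreducible Stein space $W$ of dimension $\leq n$. A noetherian ring is \emph{admissible} if it has dimension $\leq n$ and all its residue fields are admissible. This class is stable under localisation and under henselisation of local rings. The relation between isotropy and splitting degrees that we use next is well known; see \cite{kr}.

\begin{lem}\label{index}
If $F$ is admissible and $k\geq1$, every class of $H^k(F)$ vanishes on an extension of degree $\leq2^{C(n)}$.
\end{lem}
\begin{proof}
A form in $m$ variables over an extension of degree $r$ of $\mer(W)$ amounts to $r$ forms in $mr$ variables over $\mer(W)$. By Theorem \ref{tsen}, anisotropic forms over $F$ have dimension $\leq C(n)$. By (E6) our class comes from an anisotropic form of even dimension. As $\C\subset F$, this form becomes hyperbolic once we adjoin the square roots of its diagonal coefficients.
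\end{proof}

\begin{lem}\label{fields}
If $F_i$ is a family of admissible fields, then $H^k(\prod_iF_i)=\prod_iH^k(F_i)$.
\end{lem}
\begin{proof}
Consider the directed set of families of Galois extensions $F_i'\subset\overline{F_i}$ of bounded degree. For such a family, $B:=\prod_iF_i'$ is a finite \'etale cover of $\prod_iF_i$, and $B^{\otimes(p+1)}=\prod_iF_i'^{\otimes(p+1)}$. We compare the \v Cech spectral sequences with terms
$$
H^q(B^{\otimes(p+1)})\quad\text{and}\quad\prod_iH^q(F_i'^{\otimes(p+1)}),
$$
which converge to the two sides of the statement. They agree for $q=0$, because idempotents of a product are computed componentwise.

For $q>0$ both vanish in the direct limit. Indeed, the limit of the rings $B^{\otimes(p+1)}$ is zero-dimensional with algebraically closed residue fields, so it has no higher cohomology. On the other side, $F_i'^{\otimes(p+1)}$ is a product of a bounded number of copies of $F_i'$, and Lemma \ref{index} applies.
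\end{proof}

Let $R_i$ be admissible rings, $R:=\prod_iR_i$, and let $Y_i'\subset Y_i$ be closed subsets of $\Spec R_i$. Define
$$
H^k(R;Y,Y'):=\varinjlim H^k_{V(I)}(\Spec R\setminus V(I')),
$$
where $I\subset I'$ run over the finitely generated ideals of $R$ whose components define $Y_i$ and $Y_i'$. Such ideals exist, because $n+1$ equations suffice to define a closed subset of $\Spec R_i$. Products of ideals show that the system is directed. In the limit we may thus raise the equations to powers that depend on $i$.

\begin{prop}\label{products}
The map $H^k(R;Y,Y')\to\prod_iH^k_{Y_i}(\Spec R_i\setminus Y_i')$ is bijective for all $k$.
\end{prop}
\begin{proof}
Let $e$ bound the dimensions of the local rings at the points of the sets $Y_i\setminus Y_i'$, and let $w$ bound the dimensions of these sets. We use lexicographic induction on $(e,w)$. If all the sets are empty, both sides vanish.

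Let $Y_i''$ run over the closed sets between $Y_i'$ and $Y_i$ that contain no generic point $\eta$ of $Y_i\setminus Y_i'$. The statement holds for $(Y'',Y')$ by induction on $w$. By the exact sequences of the triples, it is enough to prove it for $(Y,Y'')$ in the limit over $Y''$.

In this limit the target becomes $\prod_{i,\eta}H^k_\eta(R^h_{i,\eta})$, where $R^h_{i,\eta}$ is the henselian local ring at $\eta$. By prime avoidance, the source becomes $\varinjlim_IH^k_{V(I)}(\prod_iR_i')$, where $R_i'$ is the semilocalisation of $R_i$ at the points $\eta$. As $I$ is finitely generated, $\prod_iR_i'\to\prod_{i,\eta}R^h_{i,\eta}$ is bijective modulo each power of $I$. Moreover, the ideals $I$ are cofinal among the finitely generated ideals of the last product whose components define the closed points. By (E3) we are reduced to the case in which $(R_i,\gtm_i)$ is henselian local of dimension $\leq e$, $Y_i=\{\gtm_i\}$ and $Y_i'=\varnothing$.

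The statement holds for the punctured spectra of these rings by induction on $e$. It also holds for the whole spectra: the pair $(\prod_iR_i,\prod_i\gtm_i)$ is henselian, so (E4) reduces this case to Lemma \ref{fields}. The five lemma finishes the proof.
\end{proof}

\section{The comparison theorem}\label{s6}

For a closed analytic subset $Z$ of a Stein space $S$ with algebra $A$, put $H^k_Z(A):=\varinjlim_IH^k_{V(I)}(A)$, with $I$ as in Theorem \ref{main}. Consider the assertion
\begin{itemize}
\item[$({\rm P}_w)$] \emph{$H^k_Z(A)\to H^k_Z(S)$ is bijective for all $k$, all $S$ and all $Z$ with $\dim(Z)\leq w$.}
\end{itemize}
By (E1), the conclusion of $({\rm P}_w)$ is equivalent to the first assertion of Theorem \ref{main} for $(S,Z)$. Also $({\rm P}_{-1})$ holds, because a finitely generated ideal without zeros is trivial. For the inductive step we first look at one component of $Z$ and then at all of them together.

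\begin{lem}\label{one}
Assume $({\rm P}_{w-1})$. Let $I\subset A$ be finitely generated, let $W$ be a $w$-dimensional component of $Z:=\ceros(I)$ and let $\gtp$ be its ideal. Then
$$
H^k_\gtp(A_\gtp)=\varinjlim_{h\notin\gtp}H^k_Z(S\setminus\ceros(h)).
$$
\end{lem}
\begin{proof}
\noindent{\sc Step 1}. \emph{If $\cL$ is a finite locally constant sheaf of $\Z/2$-modules on a non-empty open subset of $\Spec\an(W)$, then}
\begin{equation}\label{coeff}
H^p(\mer(W),\cL)=\varinjlim_{h\notin\gtp}H^p(W\setminus\ceros(h),\cL^{\rm an}).
\end{equation}
Choose a Galois extension of $\mer(W)$ that trivialises $\cL$, defined by a monic polynomial $g\in\an(W)[y]$. Then $W':=\{g=0\}\subset W\times\C$ is a Stein space of dimension $w$ with algebra $\an(W)[y]/(g)$. Each non-zero element of this algebra divides its norm. Hence (E1) and $({\rm P}_{w-1})$ give the analogue of \eqref{coeff} for $W'$ and constant coefficients. The Hochschild--Serre spectral sequences yield \eqref{coeff}.

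\smallskip\noindent{\sc Step 2}. Let $\cH$ be the $q$th local cohomology sheaf of $\Z/2$ on $\Spec A$ with supports in $V(I)$. Its analytification is the corresponding sheaf $\cH_Z$ on $S$. Indeed, on the stalk at $x$ this follows from base change (E5) along $A_{\gtm_x}\to\an_{S,x}$ and from (E2).

Let $A'$ be an excellent localisation of $A$ whose spectrum contains a neighbourhood of a point of $W$. By (E5), $\cH$ is constructible on $\Spec A'$, so its stalk at $\gtp$ is finite. For a suitable $h\notin\gtp$, this stalk extends to a locally constant sheaf $\cL$ on $\Spec\an(W)[1/h]$, with a morphism from $\cL$ to the restriction of $\cH$ that is bijective at $\gtp$. By constructibility the morphism is bijective on a dense open subset of $\Spec(A'/\gtp A')[1/h]$.

Using a Whitney stratification of $(S,Z)$, we may assume that $\cH_Z$ is locally constant on $W\setminus\ceros(h)$ and that $\ceros(h)$ contains the other components of $Z$. Then $\cL^{\rm an}\to\cH_Z$ is a morphism of locally constant sheaves on the connected space $W\setminus\ceros(h)$. By the previous paragraph it is bijective at some point, so it is an isomorphism.

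Now \eqref{coeff} says that the local-to-global spectral sequences converging to the two sides of the statement have the same second page.
\end{proof}

\begin{lem}\label{all}
Let $I\subset A$ be finitely generated, let $W_i$ be some of the irreducible components of $\ceros(I)$ and let $\gtp_i$ be their ideals. Put $D:=A\setminus\bigcup_i\gtp_i$. Then $D^{-1}A\to\prod_iA_{\gtp_i}$ is bijective modulo each power of $I$.
\end{lem}
\begin{proof}
A coherent sheaf whose support contains no $W_i$ is killed by an element of $D$. Indeed, pick points $x_i\in W_i$ outside the support. They form a closed discrete set, so the annihilator has a section with value $1$ at all of them. Consequently, the exact functor $D^{-1}H^0(S,\cdot)$ inverts every morphism that is bijective at all $\gtp_i$.

Let $\cF:=\an_S/I^m\an_S$, so that $H^0(S,\cF)=A/I^m$. Let $\cF_i$ be the quotient of $\cF$ by a power of the ideal sheaf of $W_i$ so high that $(\cF_i)_{\gtp_i}=\cF_{\gtp_i}$. The sum $\cF':=\bigoplus_i\cF_i$ is locally finite, hence coherent. Our functor inverts $\cF\to\cF'$. It also inverts the endomorphism of $\cF'$ given by any family $h_i\in A\setminus\gtp_i$. Thus $D^{-1}(A/I^m)$ is the localisation of $\prod_iH^0(S,\cF_i)$ at $\prod_i(A\setminus\gtp_i)$, which is $\prod_iA_{\gtp_i}/I^mA_{\gtp_i}$.
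\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $({\rm P}_{w-1})$ and let $\dim(Z)=w$. Let $W_i$ be the $w$-dimensional components of $Z$, and keep the notation of Lemma \ref{all}. For finitely generated ideals $I\subset I'$ with $\ceros(I)=Z$ and $\dim(\ceros(I'))<w$, compare the sequence
$$
\cdots\to H^k_{V(I')}(A)\to H^k_{V(I)}(A)\to H^k_{V(I)}(\Spec A\setminus V(I'))\to\cdots
$$
with its topological counterpart and pass to the limit. The first terms agree by $({\rm P}_{w-1})$, so it remains to compare the third ones.

A general linear combination of generators of $I'$ lies in $D$. Hence the algebraic third term has limit $\varinjlim_IH^k_{V(I)}(D^{-1}A)$. By Lemma \ref{all} and (E3) this equals
\begin{equation}\label{third}
\varinjlim_IH^k_{V(I)}\Big(\prod_iA_{\gtp_i}\Big).
\end{equation}
Given any exponents $e_i$, there exists a finitely generated ideal with zero-set $Z$ whose image in each $A_{\gtp_i}$ lies in $\gtp_i^{e_i}A_{\gtp_i}$. It suffices to apply \S\ref{loc} to the intersection of the ideal sheaf of $Z$ with the $e_i$th powers of those of the $W_i$. Thus the ideals in \eqref{third} are cofinal among those of Proposition \ref{products}. The rings $A_{\gtp_i}$ are admissible for $n=\dim(S)$, so \eqref{third} equals $\prod_iH^k_{\gtp_i}(A_{\gtp_i})$.

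On the topological side, $Z\setminus\ceros(I')$ is eventually the disjoint union of the sets $W_i\setminus\ceros(I')$. Any family of proper analytic subsets of the $W_i$ is locally finite, so the sets to be removed can be chosen independently for each $i$. The limit is therefore
$$
\prod_i\ \varinjlim_{h\notin\gtp_i}H^k_Z(S\setminus\ceros(h)).
$$
The comparison map is the product of the isomorphisms of Lemma \ref{one}. This proves $({\rm P}_w)$, and hence the first assertion.

Finally, $\mer(S)$ is the total ring of fractions of $A$, and a finitely generated ideal has nowhere dense zero-set exactly when it contains a non-zero divisor. The second assertion follows by taking the limit over $Z$.
\end{proof}

\begin{remark}\label{odd}
The prime $2$ enters Sections \ref{s5} and \ref{s6} only through Lemma \ref{index}. The same proof gives Theorem \ref{main} modulo an odd prime $\ell$, provided that classes modulo $\ell$ over admissible fields are killed by extensions of bounded degree. We do not know such a bound in all degrees, even for function fields of complex algebraic varieties.
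\end{remark}

\section{Quadratic forms and sums of squares on $C$-analytic sets}\label{s7}

Let $S$ be a Stein space with an antiholomorphic involution. Then $\an(S)=\an(S)^G\otimes_\R\C$, and the comparison maps have equivariant versions \cite[\S1]{b2}. Theorem \ref{main} and the Hochschild--Serre spectral sequences give
\begin{equation}\label{equiv}
H^k(\mer(S)^G)=\varinjlim_ZH^k_G(S\setminus Z),
\end{equation}
where $Z$ is invariant and nowhere dense.

Let $X\subset\R^d$ be an irreducible $C$-analytic set of dimension $n$. By an \emph{invariant Stein complexification} we mean the smallest analytic subset $S\supset X$ of a sufficiently small invariant Stein neighbourhood of $\R^d$ in $\C^d$. It is invariant and irreducible of dimension $n$, and $S^G=X$ \cite{wb}. The ring $\an(X)$ is the union of the rings $\an(S)^G$, so $\mer(X)$ is the union of the fields $\mer(S)^G$.

\begin{proof}[Proof of Theorem \ref{real}]
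(i) Take the limit of \eqref{equiv} over $S$ and use (E6).

(ii) The function $f$ is a sum of $2^r$ squares if and only if the Pfister form $\langle1,-f\rangle\otimes\langle1,1\rangle^{\otimes r}$ is hyperbolic \cite[Ch.~X]{l}. By (E6) this means that $(f)\,\omega^r=0$ in $H^{r+1}(\mer(X))$, and we apply (i).

(iii) Choose $S$ such that $f\in\an(S)^G$ and put $F:=\mer(S)^G$. As $f\geq0$ on $X$ and $f\neq0$, the element $-f$ is not a square in $F$. The Stein space $S':=\{y^2+f=0\}\subset S\times\C$, endowed with conjugation, satisfies $\mer(S')^G=F(\sqrt{-f})$.

Let $h\in\an(S)^G$ be non-zero and vanish on $\ceros(f)$ and on the singular locus of $S$. Then $U:=S'\setminus\ceros(h)$ is a Stein manifold of dimension $n$. The group $G$ acts freely on it, because a fixed point would give a point of $X$ where $f<0$. An invariant strictly plurisubharmonic exhaustion of $U$ can be perturbed so that it induces a Morse function on $U/G$, and all its indices are $\leq n$. Hence $\omega^{n+1}=0$ in $H^{n+1}_G(U)=H^{n+1}(U/G)$.

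By \eqref{equiv}, $\omega^{n+1}$ vanishes over $F(\sqrt{-f})$. No power of $\omega$ vanishes over a real closed field, so $F(\sqrt{-f})$ has no orderings. Thus $f$ is positive in all orderings of $F$ and is a sum of squares in $F$. Consequently, $(f)\,\omega^r=0$ in $H^{r+1}(F)$ for some $r\geq n$.

Morse theory and Theorem \ref{main} also give $H^k(\mer(S))=0$ for $k>n$. The exact sequence of the quadratic extension $\mer(S)=F(\sqrt{-1})$,
$$
H^k(\mer(S))\longrightarrow H^k(F)\xrightarrow{\ \omega\ }H^{k+1}(F),
$$
shows that multiplication by $\omega$ is injective on $H^k(F)$ for $k>n$. We conclude that $(f)\,\omega^n=0$.
\end{proof}

\end{document}
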